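\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\gep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[De Gennes' $t^{1/4}$ law]{A polymer with reflection on periodic obstacles and de Gennes' $t^{1/4}$ law}
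\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a chain of $2N+1$ Brownian beads, joined by finitely extensible springs and reflected on a periodic array of hard obstacles. We prove de Gennes' predictions for the mean square displacement of the middle bead: it is asymptotic to $C_1t^{1/4}$ for $1\ll t\ll N^2$ and to $C_2(t/N)^{1/2}$ for $N^2\ll t\le N^{3-\gep}$. In the first regime the rescaled trajectory converges to a Brownian path evaluated at an independent fractional Brownian motion of index $1/4$. The proof rests on an integration by parts formula along the chain and uses no spectral gap estimate for long chains.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to derive the subdiffusive laws of reptation theory from the Brownian dynamics of a polymer among fixed obstacles. We fix a periodic open set $\Omega\subset\R^d$, the region left free by the obstacles, and we consider the system
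\begin{equation}\label{sde}
\left\{\begin{array}{l}
dX_i=-\nabla_iU(X)\,dt+\sqrt2\,dB_i+\mathbf n(X_i)\,d\eta_i,\qquad -N\le i\le N,\\[6pt]
X_i(t)\in\overline\Omega,\qquad d\eta_i\ge0,\qquad \int \mathbf 1_{\{X_i\notin\partial\Omega\}}\,d\eta_i=0,
\end{array}\right.
\end{equation}
where $U(x)=\sum_{i=-N}^{N-1}V(x_{i+1}-x_i)$, the $B_i$ are independent Brownian motions in $\R^d$, and $\mathbf n$ is the inner normal to $\partial\Omega$. The spring potential $V$ blows up at a finite length, so that a bond cannot jump over an obstacle. The basic examples are the plane with a small disc removed around each point of $\Z^2$, and the space with a smooth neighbourhood of the edges of the cubic lattice removed.

Without obstacles, and with harmonic springs, \eqref{sde} is the Rouse model, a discrete stochastic heat equation. The mean square displacement of a bead then grows like $t^{1/2}$ up to times of order $N^2$. De Gennes \cite{dg} argued in 1971 that obstacles confine the chain to a \emph{tube}, inside which it moves by the diffusion of small defects of stored length. Since the tube has the shape of a random walk, he obtained
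\begin{equation}\label{prediction}
\E|X_0(t)-X_0(0)|^2\sim
\begin{cases}
C_1\,t^{1/4},&1\ll t\ll N^2,\\
C_2\,(t/N)^{1/2},&N^2\ll t\ll N^3.
\end{cases}
\end{equation}
This picture is the basis of the Doi--Edwards theory \cite{de}, and the exponent $1/4$ is its usual test in simulations. A formulation of the first line as a double limit is given in \cite[Section I]{esb}.

The derivations of \eqref{prediction} that we know start from a model in which the tube, or the one-dimensional motion of the defects, is part of the definition. Ebert, Sch\"afer and Baumg\"artner \cite{esb} compute exactly the motion inside the tube when the defects are independent walkers, decoupled from the shape of the chain. For the repton model and related lattice models we refer to \cite{vld}. For chains which are only forbidden to cross the obstacles, such as the lattice chain of Evans and Edwards \cite{ee}, the evidence is numerical, see \cite{bes} and, for a recent study with excluded volume, \cite{tian}. Here we prove \eqref{prediction} for \eqref{sde} in the whole range $1\ll t\le N^{3-\gep}$, including the crossover, and we find the scaling limit of the trajectory. To our knowledge this is the first proof of the $t^{1/4}$ asymptotics for a model in which the tube is not postulated.

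Gaussian subdiffusive limits are classical for a tagged particle in a single file, see \cite{harris,arratia,ps}. The present problem differs in two respects. First, the coordinate along the tube is a non-local function of the chain, and its drift is not a discrete gradient. Second, the bulk dynamics preserves the homotopy class of the chain, and so has infinitely many conserved quantities. Varadhan's method for non-gradient systems \cite{var}, used for equilibrium fluctuations in \cite{lu,chang}, requires a description of the ergodic components and a sharp spectral gap on them. We have neither. Lattice systems which conserve a whole word have been analysed by physical arguments in \cite{bd,fwk}.

Our approach uses Dirichlet forms and the Markov property of the equilibrium chain in the index $i$. Decomposing a function into martingale differences along the chain, we obtain an integration by parts formula for every stationary divergence-free vector field, see Proposition \ref{ibp}. This gives a convergence of resolvents in the spirit of \cite{ks}, without any need to list the conserved quantities. The other ingredients have known origins. The coding of homotopy classes by a tree goes back to \cite{hp,kn}, and the projection on divergence-free fields to \cite{kv}. The proof that the mobility is positive is a rigorous use of de Gennes' defects. Reflection terms are identified through an integration by parts and their Revuz measures, as in \cite{za} and, for a string in a convex domain, \cite{bou}.

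\medskip
Section 2 contains the assumptions and the main results. Sections 3 and 4 describe the chain at equilibrium and its tube. In section 5 we represent line integrals of $X$, and in section 6 we show that the mobility along the tube is positive. The integration by parts formula is proved in section 7 and applied to resolvents in section 8. Sections 9 and 10 treat the motion along the tube and in space.

\section{Setting and notations}

Let $d\ge2$ and let $\mathbb L$ be the set of points of $\R^d$ with at least two integer coordinates. We assume that $\Omega$ is open, connected and $\Z^d$-periodic, with smooth boundary, and that $\overline\Omega\cap\mathbb L=\emptyset$. The maximal bond length $b\in(0,1/10)$ satisfies:
\begin{itemize}
\item[(H1)] the distance between $\overline\Omega$ and $\mathbb L$ is larger than $5b$;
\item[(H2)] for all $x\in\overline\Omega$ there are orthonormal coordinates $u=(u',u^d)$ and a smooth $\frac1{100}$-Lipschitz function $\mathsf g$ such that
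\[
\Omega\cap B(x,5b)=\{u\in B(x,5b):u^d>\mathsf g(u')\}.
\]
\end{itemize}
Given $\Omega$, both conditions hold for all small $b$. The potential is
\[
V(z)=-\alpha\log\left(1-|z|^2/b^2\right)+V_0(z)\quad\text{if }|z|<b,
\]
and $V=+\infty$ otherwise, where $\alpha>1$ and $V_0$ is smooth and even on $\R^d$. For $V_0=0$ this is the usual FENE spring. The function $k:=e^{-V}$ is $C^1$, it is comparable to $(b-|z|)_+^\alpha$, and $\int|\nabla V|^2k\,dz<\infty$.

Let $M:=\overline\Omega/\Z^d$. A chain is determined up to a translation of $\Z^d$ by its image in $M^{2N+1}$. Throughout, this image of $X$ is stationary, with law
\[
\nu_N(dx):=Z_N^{-1}e^{-U(x)}\,dx.
\]
The construction is recalled in section \ref{secdir}.

Given a finite measure $m$ on $[0,\infty)$, we set
\[
\sigma:=\int m(dz),\qquad \kappa:=\int z^{-1/2}\,m(dz),\qquad
\Psi_t(q):=\int\frac{1-e^{-tzq^2}}{zq^2}\,m(dz),
\]
where the last integrand equals $t$ if $zq^2=0$, and
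\[
\Gamma_N(t):=\frac1N\sum_{l\in\Z}\Psi_t\Big(\frac{\pi l}N\Big),\qquad
\Gamma_\infty(t):=\frac1\pi\int_\R\Psi_t(q)\,dq=2\kappa\sqrt{t/\pi}.
\]
Since $\Psi_t$ is non-increasing in $|q|$,
\begin{equation}\label{gamma}
\Gamma_N(t)\ge\sigma t/N,\qquad
\Gamma_\infty(t)-\sigma t/N\le\Gamma_N(t)\le\Gamma_\infty(t)+\sigma t/N.
\end{equation}
Our first result is the following.

\begin{theorem}\label{main}
There are a positive definite matrix $\Sigma$ and a finite measure $m$, depending only on $\Omega$ and $V$, with $0<\sigma,\kappa<\infty$, such that the following holds. Let $\gep\in(0,1)$ and let $T,N\to\infty$ with $T\le N^{3-\gep}$. Then
\[
\E|X_0(T)-X_0(0)|^2\sim\tr\Sigma\,\sqrt{2\Gamma_N(T)/\pi}.
\]
In particular,
\[
\E|X_0(T)-X_0(0)|^2\sim
\begin{cases}
2\pi^{-3/4}\sqrt\kappa\,\tr\Sigma\;T^{1/4}&\text{if }T/N^2\to0,\\[2pt]
\sqrt{2\sigma/\pi}\,\tr\Sigma\;(T/N)^{1/2}&\text{if }T/N^2\to\infty.
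\end{cases}
\]
\end{theorem}

The second result describes the trajectory. Let $(W(u))_{u\in\R}$ be a two-sided Brownian motion in $\R^d$ with covariance $\Sigma$ and $W(0)=0$.

\begin{theorem}\label{main2}
Suppose moreover that $T/N^2\to t_*\in[0,\infty]$. Then
\[
\left(\Gamma_N(T)^{-1/4}\big(X_0(Tt)-X_0(0)\big)\right)_{t\ge0}\Longrightarrow\big(W(Z_t)\big)_{t\ge0}
\]
in law in $C([0,\infty);\R^d)$, and all moments at fixed times converge. Here $Z$ is a continuous centred Gaussian process with stationary increments, independent of $W$, with
\[
\E Z_t^2=
\begin{cases}
\sqrt t&\text{if }t_*=0,\\
\Gamma_1(t_*t)/\Gamma_1(t_*)&\text{if }0<t_*<\infty,\\
t&\text{if }t_*=\infty.
\end{cases}
\]
\end{theorem}

Thus $W$ is the frozen tube and $Z$ is the displacement along it. For $t_*=0$ the process $Z$ is a fractional Brownian motion of index $1/4$.

\begin{rem}{\rm
The measure $m$ is defined in \eqref{defm}. The heuristic picture of a Rouse chain in a tube corresponds to a Dirac mass. We do not decide whether $m$ is a Dirac mass; given $\sigma$ and $\kappa$, this affects only the shape of the crossover. As in \cite{dg}, the beads have no excluded volume or hydrodynamic interaction.}
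\end{rem}

\subsection{Notations}
Constants $c,C$ are positive, may change from line to line, and never depend on $N$. On $M^\Z$ we set $\tau_af(x):=f((x_{i+a})_i)$ and we write $\nabla_i$ for the gradient in $x_i$. The $\sigma$-field generated by $(x_i)_{i\in I}$ is $\cF_I$. We denote by $\cC$ the space of $C^1$ functions of finitely many beads. A \emph{form} is a family $\omega=(\omega_i)_i$ of $\R^d$-valued functions, and $|\omega|^2:=\sum_i|\omega_i|^2$. The scalar product and the norm of $L^2(\nu_N)$, for functions and for forms, are $\la\cdot,\cdot\ra_N$ and $\|\cdot\|_N$. Without a subscript they refer to the measure $\nu$ defined next.

\section{The chain at equilibrium}

The kernel $k(y-x)$ on $M$ is continuous and symmetric. Since $M$ is connected, one of its iterates is strictly positive. Let $\lambda_0$ be its Perron eigenvalue and $h>0$ the eigenfunction with $\int_Mh^2=1$; then $h$ is $C^1$. Let $\nu$ be the law on $M^\Z$ of the stationary reversible Markov chain with transition density
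\[
\mathsf p(x,y):=\frac{k(y-x)h(y)}{\lambda_0h(x)}.
\]
By Doeblin's theorem,
\begin{equation}\label{mix}
\sup_{x,y}\left|\mathsf p^l(x,y)/h(y)^2-1\right|\le Ce^{-cl}.
\end{equation}
On $\cF_{[-N,N]}$ we have $\nu_N=w\nu$, with $w$ proportional to $1/(h(x_{-N})h(x_N))$. We use this formula to extend $\nu_N$ to $M^\Z$. By \eqref{mix},
\begin{equation}\label{w}
c\le w\le C,\qquad \left|\nu(w\,|\,\cF_{[-N+r,N-r]})-1\right|\le Ce^{-cr}.
\end{equation}
We set
\[
E_a:=\nu(\,\cdot\,|\,\cF_{[a,\infty)}),\qquad P_a:=E_a-E_{a+1}.
\]
These operators preserve $\cC$. The $P_a$ are mutually orthogonal projections, and $E_a+\sum_{a'<a}P_{a'}$ is the identity.

\begin{lemma}\label{gordin}
Let $f$ be bounded and centred. Suppose that for every $l$ it agrees with an $\cF_{[0,l]}$-measurable function outside a set of probability $Ce^{-cl}$. Then, for $p\ge2$,
\[
\Big\|\sum_ac_a\tau_af\Big\|_{L^p}\le C_p\Big(\sum_ac_a^2\Big)^{1/2},\qquad
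\Big\|\max_{i\le l}\Big|\sum_{0\le a<i}\tau_af\Big|\Big\|_{L^p}\le C_p\sqrt l.
\]
\end{lemma}
\begin{proof}
We use Gordin's decomposition \cite{gordin}. By \eqref{mix}, $\|E_rf\|_{L^p}$ decays exponentially. Hence $f=\sum_{r\ge0}P_rf$ with summable $L^p$ norms. For each $r$, $(\tau_aP_rf)_a$ is a sequence of reverse martingale differences. Apply the inequalities of Burkholder and Doob and sum over $r$.
\end{proof}

The lemma applies to the bond $x_1-x_0\in\R^d$, which is centred by reversibility. Moreover, by \eqref{mix} there is a continuous periodic $u$ such that, for the chain lifted to $\R^d$, $x_i+u(x_i)$ has stationary ergodic martingale increments. Let $\Sigma$ be their covariance. If $\Sigma e=0$, then $e\cdot(x+u(x))$ is constant on the connected set $\Omega$, so that $e=0$. The martingale invariance principle gives, locally uniformly in law under $\nu$,
\begin{equation}\label{donsker}
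\big(L^{-1/2}(x_{\lfloor Ls\rfloor}-x_0)\big)_{s\in\R}\Longrightarrow W,\qquad L\to\infty.
\end{equation}

We shall need to move beads inside $\Omega$. Fix $x\in\overline\Omega$ and a chart as in (H2). The flattening map $u\mapsto(u',u^d-\mathsf g(u'))$ preserves volume. For $y,z\in\overline\Omega\cap B(x,3b)$, let $\gamma_s(y,z)$, $s\in[0,1]$, be the curve from $y$ to $z$ which is affine in the flattened coordinates. It stays in $\overline\Omega\cap B(x,5b)$, and
\begin{equation}\label{interp}
|\gamma_s(y,z)-(1-s)y-sz|\le\tfrac1{50}s(1-s)|y-z|,\qquad |\partial_s\gamma_s|\le2|y-z|.
\end{equation}
For $x,y\in\overline\Omega$ with $|x-y|\le b$ we set
\[
\Omega_{x,y}:=\Omega\cap B\big(\tfrac{x+y}2,\tfrac b{10}\big).
\]
This set contains the ball of radius $b/50$ centred at height $b/20$ above $\gamma_{1/2}(x,y)$. Its volume is therefore bounded below.

The next lemma allows us to remove the ends of the chain.

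\begin{lemma}\label{ends}
Let $r<N$, $G\in C^1(M^{2N+1})$ and $G^r:=\nu_N(G\,|\,\cF_{[-N+r,N-r]})$. Then $G^r\in\cC$ and $\|\nabla G^r\|_N\le C_r\|\nabla G\|_N$. For $|i|<N-r$, $\nabla_iG^r$ is the conditional expectation of $\nabla_iG$.
\end{lemma}
\begin{proof}
We first show that $q_x(dy):=k(y-x)\mathbf 1_\Omega(y)\,dy$ satisfies a Poincar\'e inequality, uniformly in $x$. Let $z$ be uniform in $\Omega_{x,x}$ and $y_s:=\gamma_s(z,y)$. By \eqref{interp}, $|y_s-x|\le(1-s)b/5+s|y-x|$, so that $k(y-x)\le Ck(y_s-x)$. The Jacobian of $y_s$ is at least $2^{-d}$ with respect to $y$ if $s\ge1/2$, and with respect to $z$ if $s\le1/2$. Hence the image of $q_x(dy)\,\mathbf 1_{\Omega_{x,x}}(z)dz$ under $y_s$ is at most $Cq_x$. Integrating $\nabla f$ along $y_s$, we get
\[
\int\!\!\int_{\Omega_{x,x}}|f(y)-f(z)|^2\,dz\,q_x(dy)\le C\int|\nabla f|^2dq_x,
\]
which is the claim.

Now integrate out the end beads one at a time. At each of the $2r$ steps, the conditional law of the last bead $y$ given the others has a density with respect to $q_x$ which is bounded above and below, $x$ being its neighbour. Integration commutes with the gradients in all beads except $x$. For $x$ there is the additional term $\operatorname{Cov}(G,\nabla V(y-x))$. By the Cauchy--Schwarz and Poincar\'e inequalities, its square is at most a constant times the conditional mean of $|\nabla_yG|^2$.
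\end{proof}

\section{The tube}

By (H1) there is $\delta_0\in(0,1/8)$ such that each point within $5b$ of $\overline\Omega$ has at most one coordinate within $2\delta_0$ of $\Z$. Choose a smooth non-decreasing $\mathsf s:\R\to\R$ with $\mathsf s(u+1)=\mathsf s(u)+1$, and $\mathsf s(u)=\lfloor u\rfloor$ when $\operatorname{dist}(u,\Z)\ge\delta_0$. Then
\[
\varpi(x):=(\mathsf s(x^1),\dots,\mathsf s(x^d))
\]
maps the $5b$-neighbourhood of $\overline\Omega$ into the union $\mathbb G$ of the edges of $\Z^d$. Locally it takes values in a single closed edge, and $|\varpi(x)-x|\le C$.

Let $(\T,\varrho)$ be the universal cover of $\mathbb G$, a regular tree with edges of length one. We join consecutive beads by segments, apply $\varpi$, and lift the resulting path to $\T$. Let $y_i\in\T$ be the lift of the bead $i$, and let $C_0$ bound the length of the lift of a bond. The numbers $\varrho(y_i,y_l)$ do not depend on the choice of the lift. Locally, $\varrho(y_i,y_l)$ is a function of $x_i$ and $x_l$ only, with Lipschitz constant at most $C$. The distance from $y_i$ to a vertex is locally a smooth function of $x_i$. Consequently $\varrho(y_i,y_l)$ is smooth where it exceeds $1$.

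\begin{lemma}\label{speed}
There is $c_0>0$ such that $\nu(\varrho(y_0,y_l)\le c_0l)\le Ce^{-cl}$.
\end{lemma}
\begin{proof}
The free group on $d$ generators acts on the set of pairs $(x,y)\in\overline\Omega\times\T$ with $y$ above $\varpi(x)$, and the quotient is $M$. Let $\widetilde M$ be a connected component. Since $\Omega$ is connected, its stabilizer $\mathsf G$ maps onto $\Z^d$, and is therefore a non-abelian free group. A bond is homotopic in $B(x,5b)$ to the curve $\gamma$ with the same endpoints, so the Markov chain lifts to $\widetilde M$. Its transition operator $\mathsf P$ is self-adjoint on $L^2(\widetilde M,h^2dx)$.

Let $F$ be a bounded fundamental domain, and let $S\subset\mathsf G$ be a finite symmetric set containing two non-commuting elements. For some even $r$, the kernel of $\mathsf P^r$ is bounded below on $F\times sF$ for all $s\in S$. Hence
\[
\la f,(1-\mathsf P^r)f\ra\ge c\sum_{g\in\mathsf G}\sum_{s\in S}\big(\|f\|_{L^2(gF)}-\|f\|_{L^2(gsF)}\big)^2\ge c\|f\|^2,
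\]
the last step by Kesten's theorem \cite{kesten}. Thus $\|\mathsf P\|<1$. If the lifted chain starts in $F$ and $\varrho(y_0,y_l)\le c_0l$, then at step $l$ it lies in one of at most $Ce^{Cc_0l}$ translates of $F$. By the Cauchy--Schwarz inequality this has probability at most $C\|\mathsf P\|^le^{Cc_0l}$. It remains to choose $c_0$ small.
\end{proof}

Let $\cA_r:=\{\varrho(y_0,y_l)>c_0l\text{ for all }l\ge r\}$, so that $\nu(\cA_r^c)\le Ce^{-cr}$. For large $r$, on $\cA_r$ the lifted path after $y_r$ avoids the ball of radius $C_0+6$ around $y_0$. One vertex then separates both $y_0$ and $y_1$ from all the $y_l$, $l\ge r$. Therefore
\[
j:=-\nabla_0\,\varrho(y_0,y_l),\qquad \zeta:=\varrho(y_0,y_l)-\varrho(y_1,y_l)
\]
do not depend on $l\ge r$. This defines two bounded functions $\nu$-a.e. The vector $j$ is the gradient of the coordinate along the tube, and $\zeta$ is the length of tube gained in one bond. We set $v:=\nu(\zeta)$. Lemma \ref{gordin} applies to $\zeta-v$.

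We record an elementary property of paths in a tree. Let $i\le l\le i'$, and suppose that the geodesics from $y_l$ to $y_i$ and to $y_{i'}$ have a common part of length $u$. Both halves of the path visit the end of this common part. So there are $a\in[i,l]$ and $a'\in[l,i']$ with
\begin{equation}\label{loop}
\varrho(y_a,y_{a'})\le2C_0,\qquad a'-a\ge u/C_0-1.
\end{equation}
By Lemma \ref{speed}, $u$ has an exponential tail, uniformly in the indices. For $i=0$ and $i'\to\infty$ we have $\sum_{0\le a<l}\tau_a\zeta=\varrho(y_0,y_l)-2u$. Taking expectations and letting $l\to\infty$, we obtain
\begin{equation}\label{v}
v\ge c_0>0.
\end{equation}

On a finite chain we replace the point at infinity by a bead $n\le N$. Let $\chi$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Let $\omega^i$ be the smooth bounded form whose only non-zero component is
\[
(\omega^i)_i:=-\chi(\varrho(y_i,y_n))\,\nabla_i\varrho(y_i,y_n),
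\]
and let $\ell_i:=\varrho(y_0,y_n)-\varrho(y_i,y_n)$. Fix $\delta>0$. On an intersection of at most $2n+1$ translates of $\cA_{\lfloor\delta n\rfloor}$, hence outside a set of probability exponentially small in $n$, we have
\begin{equation}\label{local}
(\omega^i)_i=\tau_ij,\qquad \ell_{i+1}-\ell_i=\tau_i\zeta,\qquad \nabla\ell_i=\omega^i-\omega^0
\end{equation}
for all $|i|\le(1-\delta)n$.

\section{The Dirichlet form}\label{secdir}

Let $\cX\subset M^{2N+1}$ be the support of $\nu_N$. The form $\cE(F,G):=\la\nabla F,\nabla G\ra_N$ on $C^1$ functions is closable, since the density of $\nu_N$ is continuous and positive on an open set of full measure. Its closure is a regular, strongly local Dirichlet form on $\cX$, whose domain contains the Lipschitz functions. Since $U$ and $\nabla U$ are in $L^2(\nu_N)$, the functions $(U^+/r)\wedge1$, $r\to\infty$, show that $\{U=\infty\}$ has zero capacity. For smooth $\omega$ the divergence theorem gives
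\begin{equation}\label{green}
-\la\omega,\nabla G\ra_N=\int G\,(\dv\omega-\omega\cdot\nabla U)\,d\nu_N+\sum_i\int G\,\omega_i\cdot\mathbf n(x_i)\,d\varsigma_i,
\end{equation}
where $\varsigma_i$ is the surface measure of $\{x_i\in\partial\Omega\}$ weighted by $Z_N^{-1}e^{-U}$. Taking for $\omega_i$ a smooth extension of $\mathbf n$, we see that $\varsigma_i$ has finite energy.

By the Fukushima decomposition and the Revuz correspondence \cite[Chapter 5]{fot}, the diffusion associated with $\cE$ solves \eqref{sde}, with $\eta_i$ the additive functional of Revuz measure $\varsigma_i$. This is our process $X$. We take it stationary and indexed by $t\in\R$, and we write $X_t$ for $X(t)$ when no confusion with a bead is possible.

For a smooth form $\omega$ we set
\[
I_t(\omega):=\int_0^t\omega(X_s)\circ dX_s,\qquad \mathsf M_t(\omega):=\sqrt2\int_0^t\omega(X_s)\cdot dB_s,
\]
where the first integral is in the Stratonovich sense. By the Lyons--Zheng decomposition \cite{lz}, $I_t(\omega)$ is half the difference between $\mathsf M_t(\omega)$ and the same functional of the time-reversed path. The Burkholder--Davis--Gundy inequality then yields
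\begin{equation}\label{lz}
\Big\|\sup_{s\le t}|I_s(\omega)|\Big\|_{L^p}\le C_p\sqrt t\,\|\omega\|_{L^p(\nu_N)},\qquad p\ge2.
\end{equation}
Thus $I_t$ extends to all square-integrable forms, and $I_t(\nabla F)=F(X_t)-F(X_0)$ for $F\in\Dom(\cE)$.

For $n\ge1$ let $d_n:=n\nabla$, with domain $\Dom(\cE)$, and let $R_n:=d_nd_n^*$. This is a non-negative self-adjoint operator on forms. Given $\omega$, the function $u:=d_n^*(1+R_n)^{-1}\omega$ is the unique solution of
\begin{equation}\label{res}
\la u,G\ra_N+\la d_nu,d_nG\ra_N=\la\omega,d_nG\ra_N,\qquad G\in\Dom(\cE),
\end{equation}
and $(1+R_n)^{-1}\omega=\omega-d_nu$. For $\lambda\ge0$ we set
\[
f_{t,s}(\lambda):=\mathbf 1_{\{s<t\}}e^{-(t-s)\lambda}-\mathbf 1_{\{s<0\}}e^{s\lambda},\qquad
q_t(\lambda):=(1+\lambda)\frac{1-e^{-t\lambda}}\lambda.
\]
A direct computation gives, for $t\ge0$ and $s_0>0$,
\begin{equation}\label{fts}
\int_\R f_{t,s}(\lambda)^2ds=\frac{1-e^{-t\lambda}}\lambda,\qquad \int_{-\infty}^{-s_0}f_{t,s}(\lambda)^2ds\le\frac{t^2}{s_0}.
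\end{equation}

\begin{prop}\label{rep}
If $\omega$ is orthogonal to all gradients, then $I_t(\omega)=\mathsf M_t(\omega)$. For every square-integrable $\omega$, with $B^n_s:=n^{-1}B_{n^2s}$,
\begin{equation}\label{clark}
\frac1nI_{n^2t}(\omega)=\sqrt2\int_{-\infty}^t\big(f_{t,s}(R_n)\omega\big)(X_{n^2s})\cdot dB^n_s.
\end{equation}
The part of this integral over $s<0$ equals $-\big(d_n^*(1+R_n)^{-1}q_t(R_n)\omega\big)(X(0))$.
\end{prop}
\begin{proof}
Let first $\omega$ be smooth. By It\^o's formula, $\mathsf A:=I(\omega)-\mathsf M(\omega)$ is an additive functional of bounded variation, and its Revuz measure is the one on the right of \eqref{green}. Let $u$ solve \eqref{res} with $n=1$. Then $-\cE(u,\cdot)$ is the Revuz measure of $\mathsf A_t+\int_0^tu(X_s)ds$. This functional is therefore the zero-energy part of $u(X_t)-u(X_0)$, see \cite[Section 5.4]{fot}. We obtain Nakao's formula \cite{nakao}
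\[
I_t(\omega)=\mathsf M_t(\omega-\nabla u)+u(X_t)-u(X_0)-\int_0^tu(X_s)\,ds.
\]
Both sides are continuous in $\omega\in L^2$, so it holds for all $\omega$. If $\omega$ is orthogonal to gradients, then $u=0$. This proves the first claim, and also the others for such $\omega$, since $R_n\omega=0$.

Next let $\omega=d_nF$ and $F_s:=e^{-sd_n^*d_n}F$. Then $d_nF_s=e^{-sR_n}\omega$, and the martingale $s\mapsto F_{t-s}(X_{n^2s})$ gives
\[
F(X_{n^2t})=F_{t+s_0}(X_{-n^2s_0})+\sqrt2\int_{-s_0}^t\big(e^{-(t-s)R_n}\omega\big)(X_{n^2s})\cdot dB_s^n.
\]
Subtract the same identity for $t=0$. By the spectral theorem $F_{t+s_0}-F_{s_0}\to0$ in $L^2$ as $s_0\to\infty$, whence \eqref{clark}. The part over $s<0$ is the conditional expectation given the past. It equals $(F_t-F)(X(0))$, which is the stated expression. The general case follows by linearity and continuity.
\end{proof}

\section{The mobility}

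Let $H:=L^2(\nu;\R^d)$. For $f\in\cC$ we set $\overline\nabla f:=\sum_a\tau_{-a}\nabla_af$, so that $\tau_i\overline\nabla f$ is the gradient in $x_i$ of the formal sum $\sum_a\tau_af$. Let $\cS$ be the orthogonal complement of $\overline\nabla\cC$ in $H$, and let $\Pi$ be the orthogonal projection on $\cS$. Thus $\Phi\in\cS$ means that
\begin{equation}\label{divfree}
\sum_i\la\tau_i\Phi,\nabla_iF\ra=0,\qquad F\in\cC.
\end{equation}
The following result says that the chain is able to slide along its tube.

\begin{prop}\label{mobility}
We have $\Pi j\ne0$.
\end{prop}
\begin{proof}
We insert one extra bead and carry it across a bond. Let $x$ have law $\nu$. Given $x$, let $z_0,z_1$ be independent and uniform in $\Omega_{x_0,x_1}$ and $\Omega_{x_1,x_2}$. Using a chart at $x_0$, chosen measurably, set
\[
x^s:=(\dots,x_{-1},x_0,\gamma_s(z_0,x_1),\gamma_s(x_1,z_1),x_2,x_3,\dots),\qquad s\in[0,1],
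\]
with $x_0$ in position $0$. Only the beads $1$ and $2$ move.

We claim that the law of $x^s$ is at most $C\nu$. By \eqref{interp},
\begin{gather*}
|x^s_1-x_0|\le\tfrac7{10}(1-s)b+s|x_1-x_0|,\qquad
|x_2-x^s_2|\le\tfrac7{10}sb+(1-s)|x_2-x_1|,
\end{gather*}
and $|x^s_2-x^s_1|\le\frac7{10}b$. The density of $(x_0,z_0,x_1,z_1,x_2)$ is therefore at most
\[
Ck(x_1-x_0)k(x_2-x_1)\le Ck(x_1^s-x_0)\,k(x_2^s-x_1^s)\,k(x_2-x_2^s).
\]
The Jacobian of $(x_1^s,x_2^s)$ is $(1-s)^{2d}$ with respect to $(z_0,x_1)$, and $s^{2d}$ with respect to $(x_1,z_1)$. We use the first pair if $s\le1/2$ and the second otherwise, and integrate the remaining variable over a bounded set. The law of $(x^s_0,\dots,x^s_3)$ is then at most a constant times the corresponding marginal of $\nu$. The Markov property gives the claim.

Let $f\in\cC$ and $\Phi:=j-\overline\nabla f$, and consider
\[
\Theta(\Phi):=\E\int_0^1\sum_{i=1,2}\tau_i\Phi(x^s)\cdot\partial_sx_i^s\,ds.
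\]
By the claim, $|\Theta(\Phi)|\le C\|\Phi\|$.

The configuration $(x^1_{i+1})_i$ has the same law as $x^0$. Hence, with $e_a:=\E\,\tau_af(x^0)$,
\[
\Theta(\overline\nabla f)=\sum_a\E\big[\tau_af(x^1)-\tau_af(x^0)\big]=\sum_a(e_{a-1}-e_a)=0,
\]
because $e_a=\nu(f)$ for large $|a|$.

To compute $\Theta(j)$, lift $\varpi$ on the ball $B(x_0,5b)$ to a map $z\mapsto y(z)\in\T$ with $y(x_0)=y_0$. Set $\ell(z):=\lim_l[\varrho(y_0,y_l)-\varrho(y(z),y_l)]$. Then $\tau_ij(x^s)=\nabla\ell(x_i^s)$ for $i=1,2$, and so $\Theta(j)=\E[\ell(z_1)-\ell(z_0)]$. By stationarity, $\ell(z_0)-\ell(x_0)$ and $\ell(z_1)-\ell(x_1)$ have the same law. Thus $\Theta(j)=\nu(\zeta)=v$.

We conclude that $\|j-\overline\nabla f\|\ge v/C$ for all $f$, and $v>0$ by \eqref{v}.
\end{proof}

\section{An integration by parts formula}

\subsection{Conserved quantities}
Let $K:=P_0L^2(\nu)$; the subspace $K\cap\cC$ is dense in $K$. Let $S:=\nabla_0\log\mathsf p(x_0,x_{-1})$. Then $E_0S=0$ and $E_0|S|^2\le C$. Therefore
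\[
A:K\to H,\qquad Ag:=E_0[S\,\tau_{-1}g],
\]
is a bounded operator. For $G\in\cC$, differentiation under the integral sign gives
\begin{equation}\label{comm}
\nabla_iE_aG=\mathbf 1_{\{i\ge a\}}E_a\nabla_iG+\mathbf 1_{\{i=a\}}\beta_a,\qquad
\beta_a:=\tau_aA\,\tau_{1-a}P_{a-1}G.
\end{equation}
Indeed, the conditional law of the beads to the left of $a$ depends on the others only through the factor $\mathsf p(x_a,x_{a-1})$. The important feature of \eqref{comm} is the bound
\begin{equation}\label{bessel}
\sum_a\|\beta_a\|^2\le C\sum_a\|P_aG\|^2\le C\|G\|^2.
\end{equation}
It will take the place of a spectral gap estimate.

Let $K_0$ be the set of $g\in K$ for which there are $g^l\in K\cap\cC$ such that, in $L^2(\nu)$ as $l\to\infty$,
\begin{equation}\label{K0}
g^l\to g,\qquad \nabla_0(g^l+\tau_{-1}g^l)\to0,\qquad \nabla_rg^l\to0\ \text{ for each }r\ge2.
\end{equation}
This says that the formal sum $\sum_a\tau_ag$ has zero gradient. By a diagonal argument, $K_0$ is a closed subspace. Applying \eqref{comm} to $G=\tau_{-1}g^l$ with $i=a=0$, we get $E_0\nabla_0\tau_{-1}g^l=-Ag^l$. Therefore $\nabla_0g^l-Ag^l=E_0\nabla_0(g^l+\tau_{-1}g^l)$, and
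\begin{equation}\label{gradg}
\nabla_0g^l\to Ag,\qquad \nabla_0\tau_{-1}g^l\to-Ag.
\end{equation}
We define the bounded operators
\[
Q:=\Pi A|_{K_0}:K_0\to\cS,\qquad D:=QQ^*:\cS\to\cS.
\]
The measure $m$ of Theorem \ref{main} is the spectral measure given by
\begin{equation}\label{defm}
\int f\,dm=v^{-2}\la\Pi j,f(D)\Pi j\ra.
\end{equation}
By Proposition \ref{mobility}, $\sigma>0$ and $\kappa>0$. We prove that $\kappa<\infty$ in section \ref{sectube}.

\subsection{The formula}
In the rest of this section and in the next one, we consider a sequence of pairs $(n,N)$ with $n\to\infty$, of one of two types:
\begin{equation}\label{types}
N/n\to\infty\ \text{ and }\ \Lambda:=\R,\qquad\text{or}\qquad N=n\ \text{ and }\ \Lambda:=(-1,1).
\end{equation}
For a square-integrable function $\theta$ on $\Lambda$, extended by zero, let
\[
\theta^n_i:=\sqrt n\int_{i/n}^{(i+1)/n}\theta(u)\,du.
\]
For $\theta\in L^2(\Lambda;H)$ and $f\in L^2(\Lambda;K)$ we define a form and a function on $M^\Z$ by
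\[
(\iota_n\theta)_i:=\tau_i\theta^n_i,\qquad Y_nf:=\sum_a\tau_af^n_a.
\]
The terms of the last sum are orthogonal, so $\iota_n$ and $Y_n$ are both contractions. Let $\cT$ be the space of smooth $\varphi:\R\to\R$ such that $\varphi\in L^2(\Lambda)$ and $\varphi'$ has compact support in $\Lambda$. It is a core for the Laplacian $\Delta$ on $\Lambda$, with Neumann conditions if $\Lambda$ is bounded.

\begin{prop}\label{ibp}
Let $G_n\in\cC$ depend only on the beads $|i|<N$, with $\|G_n\|+n\|\nabla G_n\|$ bounded. Then for all $\varphi\in\cT$ and $\Phi\in\cS$
\[
\la\iota_n(\varphi\Phi),n\nabla G_n\ra+\la Y_n(\varphi'Q^*\Phi),G_n\ra\longrightarrow0.
\]
\end{prop}
\begin{proof}
Write $G=G_n$, $c_a:=\sqrt n\,\varphi(a/n)$ and $\psi_a:=c_{a+1}-c_a=(\varphi')^n_a$. Then $\sum_a\psi_a^2\le C$. The function
\[
F:=c_{-\infty}G+\sum_a\psi_{a-1}E_aG
\]
belongs to $\cC$. By \eqref{comm} and a summation by parts,
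\[
\nabla_iF=c_i\nabla_iG+\sum_{r\ge1}(c_{i-r}-c_i)P_{i-r}\nabla_iG+\psi_{i-1}\beta_i.
\]
We insert this in \eqref{divfree} and examine the three terms.

Since $\sum_{|i|<N}(c_i-n\varphi^n_i)^2\le C$, the first one contributes $\la\iota_n(\varphi\Phi),n\nabla G\ra+o(1)$. By the orthogonality of the $P_a$, the square of the second contribution is at most
\[
n^2\|\nabla G\|^2\sum_{r\ge1}\|P_{-r}\Phi\|^2\cdot\frac1n\sum_{|i|<N}\Big(\varphi\big(\tfrac{i-r}n\big)-\varphi\big(\tfrac in\big)\Big)^2.
\]
The last factor is bounded uniformly in $r,n$ and tends to $0$ for fixed $r$. So this contribution vanishes by dominated convergence. The third one is exactly $\la\Phi,Ag_n\ra$, where
\[
g_n:=\sum_a\psi_a\,\tau_{-a}P_aG\in K\cap\cC.
\]
Moreover $\la Y_n(\varphi'Q^*\Phi),G\ra=\la Q^*\Phi,g_n\ra$. It remains to prove that
\begin{equation}\label{bg}
\la\Phi,Ag_n\ra-\la Q^*\Phi,g_n\ra\to0.
\end{equation}

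By the Cauchy--Schwarz inequality, $\|g_n\|\le C\|G\|$. For $r\ge2$, \eqref{comm} gives
\[
\nabla_rg_n=\sum_a\psi_a\tau_{-a}P_a\nabla_{a+r}G,
\]
whose norm is at most $C\|\nabla G\|\to0$. In the same way,
\[
\nabla_0(g_n+\tau_{-1}g_n)=\sum_a\tau_{-a}\Big[\psi_{a-1}E_{a-1}\nabla_aG+(\psi_a-\psi_{a-1})(E_a\nabla_aG+\beta_a)\Big].
\]
By \eqref{bessel}, the norm of this sum is at most $C\|\nabla G\|+C\|G\|/n\to0$. Let $g$ be a weak limit point of $(g_n)$. By Mazur's lemma, convex combinations of tails of the sequence converge strongly to $g$, and they satisfy \eqref{K0}. Thus $g\in K_0$, and $\la\Phi,Ag\ra=\la\Phi,Qg\ra$. This proves \eqref{bg}.
\end{proof}

\section{Convergence of the resolvents}

For sequences of functions or forms, we write $a_n\approx a_n'$ if $\|a_n-a_n'\|\to0$. By \eqref{w}, one may equally use $\|\cdot\|_N$. For $\theta\in L^2(\Lambda;H)$, we define a form on the finite chain by
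\[
(J_n\theta)_i:=\nu\big((\iota_n\theta)_i\,|\,\cF_{[-N,N]}\big),\qquad |i|\le N.
\]
We call $\theta$ \emph{elementary} if it is a finite sum of terms $\psi\Phi$ with $\psi\in C_c^\infty(\Lambda)$ and $\Phi\in\cC^d$. Elementary elements of $L^2(\Lambda;K)$ are defined in the same way with $K\cap\cC$. For every $\theta$ we have
\begin{equation}\label{lln}
\|J_n\theta\|_N\le C\|\theta\|,\qquad J_n\theta\approx\iota_n\theta,\qquad |J_n\theta|^2\to\|\theta\|^2\ \text{ in }L^1(\nu_N).
\end{equation}
The bound follows from \eqref{w}. If $\theta$ is elementary, then $J_n\theta=\iota_n\theta$ for large $n$, and the last statement is a law of large numbers which follows from \eqref{mix}. The general case follows by density.

We first transfer Proposition \ref{ibp} to the chain with free ends.

\begin{lemma}\label{ibpN}
Let $\varphi\in\cT$ and $\Phi\in\cS$. Uniformly over $G\in\Dom(\cE)$ with $\|G\|_N+\|d_nG\|_N\le1$,
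\[
\la J_n(\varphi\Phi),d_nG\ra_N+\la Y_n(\varphi'Q^*\Phi),G\ra_N\to0.
\]
If $\Lambda$ is bounded and $\varphi=1$, the convergence is uniform over $\|d_nG\|_N\le1$.
\end{lemma}
\begin{proof}
It is enough to consider a sequence $G=G_n$ of $C^1$ functions. Fix $r\ge1$ and define $G^r$ as in Lemma \ref{ends}. If $\theta$ is elementary, then $\la J_n\theta,d_nG\ra_N=\la\iota_n\theta,n\nabla G^r\ra_N$ for large $n$. Only the components $|i|<N-r$ are involved, and their norm is bounded independently of $r$. Hence, by \eqref{w},
\[
\limsup_n\big|\la J_n\theta,d_nG\ra_N-\la\iota_n\theta,n\nabla G^r\ra\big|\le Ce^{-cr}\|\theta\|.
\]
Since $n\|\nabla G^r\|\le C_r$, this extends by density to all $\theta$. Similarly,
\[
\limsup_n\big|\la Y_nf,G\ra_N-\la Y_nf,G^r\ra\big|\le Ce^{-cr}\|f\|.
\]
Apply Proposition \ref{ibp} to $G^r$ and let $r\to\infty$. If $\varphi=1$, then $\la\iota_n(\varphi\Phi),\nabla G^r\ra=0$ by \eqref{divfree}. Only the first estimate is then needed, and it does not involve $\|G\|_N$.
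\end{proof}

Next we construct functions with prescribed gradients.

\begin{lemma}\label{recovery}\
\begin{enumerate}
\item If $e\in L^2(\Lambda;\cS^\perp)$, there are $u_n\in\Dom(\cE)$ with $u_n\approx0$ and $d_nu_n\approx J_ne$.
\item If $\psi\in C_c^\infty(\Lambda)$ and $g\in K_0$, there are $u_n\in\Dom(\cE)$ with $u_n\approx Y_n(\psi g)$ and $d_nu_n\approx J_n(\psi'Qg)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $e=\psi\overline\nabla f$ with $\psi\in C_c^\infty(\Lambda)$ and $f\in\cC$, take $u_n:=n^{-1}\sum_a\psi^n_a\tau_af$. Then $|u_n|\le Cn^{-1/2}$. The form $d_nu_n-\iota_ne$ has $O(n)$ non-zero components, each $O(n^{-3/2})$. The general case follows by linearity, density and a diagonal argument.

(2) Choose a compact interval of positive length in $\Lambda$, strictly to the right of the support of $\psi$. Let $\cI$ be the set of integers $a$ such that $a/n$ lies in it. Set $E^a:=\nu(\,\cdot\,|\,\cF_{(-\infty,a]})$, $Y:=Y_n(\psi g)$ and
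\[
u:=\frac1{|\cI|}\sum_{a\in\cI}E^aY.
\]
For large $n$, $u$ is $\cF_{[-N,N]}$-measurable. Fix $n$ and take $g^l$ as in \eqref{K0}. By \eqref{gradg}, for each $i$,
\[
\nabla_iY_n(\psi g^l)\to(\psi^n_i-\psi^n_{i-1})\,\tau_iAg,\qquad l\to\infty.
\]
We apply the mirror image of \eqref{comm} to $Y_n(\psi g^l)$ and let $l\to\infty$. Only finitely many components are involved. Since $\cE$ is closed, we obtain $u\in\Dom(\cE)$ and
\[
(d_nu)_i=\frac1{|\cI|}\sum_{a\in\cI,\,a\ge i}E^a\big[n(\psi^n_i-\psi^n_{i-1})\tau_iAg\big]+\frac n{|\cI|}\mathbf 1_{\{i\in\cI\}}\widehat\beta_i,
\]
where $\|\widehat\beta_i\|\le C\|(E^{i+1}-E^i)Y\|$.

Approximating $g$ and $Ag$ in $L^2$ by cylinder functions, we see that $E^{\min\cI}Y\approx Y$, that $u\approx Y$, and that the first term of $d_nu$ is $\approx\iota_n(\psi'Ag)$. The norm of the second term is at most $C\|Y-E^{\min\cI}Y\|\to0$. Finally we add to $u$ the function given by (1) for $e=\psi'(Qg-Ag)$.
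\end{proof}

Let $\cR:=(-\Delta)\otimes D$, a non-negative self-adjoint operator on $L^2(\Lambda;\cS)$. The algebraic tensor product $\cT\otimes\cS$ is a core for $\cR$. We say that a sequence $u_n\in L^2(\nu)$ is \emph{remote} if
\[
\lim_{\delta\downarrow0}\limsup_n\big\|u_n-\nu(u_n\,|\,\cF_{\{|i|\ge\delta n\}})\big\|=0.
\]
For each $f$ the sequence $Y_nf$ is remote, because $f$ is a limit of elementary functions which vanish near $0$.

\begin{prop}\label{conv}
Let $\theta\in L^2(\Lambda;H)$. For every continuous $f$ on $[0,\infty)$ vanishing at infinity,
\[
f(R_n)J_n\theta\approx J_nf(\cR)\Pi\theta.
\]
Moreover, the sequence $d_n^*(1+R_n)^{-1}J_n\theta$ is remote.
\end{prop}
\begin{proof}
We begin with $f(\lambda)=(1+\lambda)^{-1}$. All the operators are uniformly bounded. By linearity and density we may thus suppose that
\[
\theta=\varphi\Phi-\varphi''D\Phi+e,\qquad \varphi\in\cT,\quad\Phi\in\cS,\quad e\in L^2(\Lambda;\cS^\perp).
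\]
Then $(1+\cR)^{-1}\Pi\theta=\varphi\Phi$. By Lemma \ref{recovery} there are $u_n\in\Dom(\cE)$ with
\[
u_n\approx-Y_n(\varphi'Q^*\Phi),\qquad d_nu_n\approx J_n(\theta-\varphi\Phi).
\]
By Lemma \ref{ibpN},
\[
\la u_n,G\ra_N+\la d_nu_n,d_nG\ra_N-\la J_n\theta,d_nG\ra_N=o(1)\big(\|G\|_N+\|d_nG\|_N\big),
\]
uniformly in $G$. Let $\tilde u_n:=d_n^*(1+R_n)^{-1}J_n\theta$. Subtracting \eqref{res} and choosing $G=u_n-\tilde u_n$, we obtain $\tilde u_n\approx u_n$ and $d_n\tilde u_n\approx d_nu_n$. So $\tilde u_n$ is remote, and
\[
(1+R_n)^{-1}J_n\theta=J_n\theta-d_n\tilde u_n\approx J_n(\varphi\Phi).
\]
By iteration the result holds for all positive powers of $(1+\lambda)^{-1}$. The Stone--Weierstrass theorem gives the general case.
\end{proof}

\section{The motion along the tube}\label{sectube}

Recall the forms $\omega^i$, defined with a reference bead $n\le N$. The displacement of the bead $0$ along the tube is
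\[
\xi(t):=I_t(\omega^0).
\]
Its geometric meaning is justified in the next section. We compare it with an average over many beads. For a probability density $\varphi\in C_c^\infty(-1,1)$, let
\[
\omega^\varphi:=\sum_i\bar\varphi_i\,\omega^i,\qquad \bar\varphi_i:=\int_{i/n}^{(i+1)/n}\varphi.
\]
Along a sequence as in \eqref{types}, we have $\sqrt n\,\omega^\varphi\approx J_n(\varphi j)$ by \eqref{local}.

\begin{lemma}\label{average}
Let $p\ge2$ and let $\varphi$ be supported in $(-\delta,\delta)$, $\delta\le1$. For all large $n$, all $N\ge n$ and $t\le n^4$,
\[
\|\xi(t)-I_t(\omega^\varphi)\|_{L^p}\le C_p\sqrt{\delta n},\qquad
\|\xi(t)\|_{L^p}\le C_p\big(\sqrt n+\sqrt{t/n}\big),
\]
with $C_p$ independent of $\varphi$ and $\delta$.
\end{lemma}
\begin{proof}
Let $F:=\sum_i\bar\varphi_i\ell_i$. By \eqref{local}, outside a set of exponentially small probability,
\[
\nabla F=\omega^\varphi-\omega^0,\qquad F=\sum_{|a|\le\delta n+1}c_a\tau_a\zeta,
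\]
with deterministic $|c_a|\le1$. All these quantities are bounded by $Cn$. By \eqref{lz}, $I_t(\omega^\varphi)-\xi(t)$ differs from $F(X(t))-F(X(0))$ by $o(1)$ in $L^p$. The first bound follows from Lemma \ref{gordin} and stationarity. For the second one, fix one $\varphi$ and use \eqref{lz} with $|\omega^\varphi|^2\le C/n$.
\end{proof}

We say that a limit in law is \emph{independent of the centre} if, for every $r_n=o(n)$, the converging variables are asymptotically independent of $(X_i(0))_{|i|\le r_n}$.

\begin{lemma}\label{clt}
The following limits hold for finite-dimensional distributions and are independent of the centre.
\begin{enumerate}
\item Under \eqref{types}, for $\theta\in L^2(\Lambda;H)$, the process $n^{-1}I_{n^2t}(J_n\theta)$ converges to a centred Gaussian process with stationary increments and variance
\[
2\Big\la\Pi\theta,\frac{1-e^{-t\cR}}{\cR}\,\Pi\theta\Big\ra.
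\]
\item If $N=n$, $T/N^2\to\infty$ and $\theta$ is the constant $j/2$, then $T^{-1/2}I_{Tt}(J_n\theta)$ converges to a Brownian motion with variance $\|\Pi j\|^2t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(\theta_s)_{s_1\le s\le s_2}$ be a bounded measurable family in $L^2(\Lambda;H)$. By \eqref{lln} and stationarity, the quadratic variation of
\[
\sqrt2\int_{s_1}^{s_2}(J_n\theta_s)(X_{n^2s})\cdot dB^n_s
\]
converges in $L^1$ to $2\int\|\theta_s\|^2ds$. By the martingale central limit theorem, the conditional law of this integral given the past at time $n^2s_1$ converges in probability to the centred Gaussian law with that variance. The same holds with any other time scale in place of $n^2$.

(1) Take a linear combination of the variables in question and represent it by \eqref{clark}. Split the integral into $V_n^-$, over $s<0$, and $V_n^+$, over $s>0$. By Proposition \ref{conv} and dominated convergence, on a bounded interval we may replace $f_{t,s}(R_n)J_n\theta$ by $J_nf_{t,s}(\cR)\Pi\theta$. By \eqref{fts}, the part over $s<-s_0$ is small in $L^2$ for large $s_0$, uniformly in $n$. Hence $V_n^-$ is asymptotically Gaussian, and so is $V_n^+$ conditionally on the past at time $0$. The variance is given by \eqref{fts}, and stationarity of the increments passes to the limit.

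It remains to see that $V_n^-$ is asymptotically independent of the centre. Since $q_t-1$ vanishes at infinity, $q_t(R_n)J_n\theta\approx J_n\theta'$ for some $\theta'$. By Propositions \ref{rep} and \ref{conv}, $V_n^-$ is therefore a remote function of $X(0)$. By \eqref{mix}, for $\delta\in(0,1)$ the conditional law of $(x_i)_{|i|\le\delta n/2}$ given $(x_i)_{|i|\ge\delta n}$ is uniformly close in total variation to its law under $\nu$. This gives the claim.

(2) By the last part of Lemma \ref{ibpN}, the projection of $J_n\Pi\theta$ on the closure of the gradients tends to $0$. By Proposition \ref{rep} and \eqref{lz},
\[
T^{-1/2}\big(I_{Tt}(J_n\Pi\theta)-\mathsf M_{Tt}(J_n\Pi\theta)\big)\to0\quad\text{in }L^2.
\]
By Lemma \ref{recovery}(1), $J_n(\theta-\Pi\theta)\approx N\nabla u_n$ with $u_n\approx0$. Its contribution is $NT^{-1/2}(u_n(X(Tt))-u_n(X(0)))+o(1)$, which tends to $0$. We conclude by the first paragraph, since $2\|\Pi\theta\|^2=\|\Pi j\|^2$.
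\end{proof}

Fix an even probability density $\varphi\in C_c^\infty(-1,1)$. Set $\varphi_\delta:=\delta^{-1}\varphi(\cdot/\delta)$ and $\hat\varphi(q):=\int e^{iqu}\varphi(u)\,du$. We diagonalize $\Delta$ and use \eqref{defm}. For $\theta=\varphi_\delta j$, the variance in Lemma \ref{clt}(1) becomes
\begin{equation}\label{variance}
\frac{v^2}\pi\int_\R|\hat\varphi(\delta q)|^2\,\Psi_t(q)\,dq\qquad\text{or}\qquad
v^2\sum_{l\in\Z}|\hat\varphi(\delta\pi l)|^2\,\Psi_t(\pi l),
\end{equation}
according as $\Lambda=\R$ or $\Lambda=(-1,1)$. By Lemma \ref{average}, these variances are bounded uniformly in $\delta$. Fatou's lemma gives $\Gamma_\infty(1)<\infty$, that is
\[
\kappa<\infty.
\]
In particular, by \eqref{gamma}, $\Gamma_N(T)$ is comparable to $\sqrt T+T/N$.

\begin{prop}\label{tubelimit}
In the setting of Theorem \ref{main2}, let $n:=\lfloor\sqrt T\rfloor$ if $t_*=0$ and $n:=N$ otherwise. Then the finite-dimensional distributions of $\xi(Tt)/(v\sqrt{\Gamma_N(T)})$ converge to those of $Z$, independently of the centre.
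\end{prop}
\begin{proof}
Suppose that $t_*<\infty$. Then $T/n^2$ tends to $t_1:=1$ if $t_*=0$, and to $t_1:=t_*$ otherwise. By Lemma \ref{average} and \eqref{lz},
\[
\limsup_n\big\|n^{-1/2}\xi(Tt)-n^{-1}I_{n^2t_1t}(J_n(\varphi_\delta j))\big\|_{L^2}\le C\sqrt\delta.
\]
As $\delta\to0$, the expressions \eqref{variance} tend to $v^2\Gamma_\infty(t)$ and $v^2\Gamma_1(t)$, by dominated convergence. We conclude by Lemma \ref{clt}(1), \eqref{gamma} and the identity $\Gamma_N(N^2t)=N\Gamma_1(t)$.

If $t_*=\infty$, use Lemma \ref{average} with $\delta=1$. Since $\sqrt N=o(\sqrt{T/N})$, for any probability density $\varphi\in C_c^\infty(-1,1)$
\[
\limsup_n\big\|\sqrt{N/T}\,\xi(Tt)-T^{-1/2}I_{Tt}(J_n(j/2))\big\|_{L^2}\le C\sqrt t\,\|\varphi-\tfrac12\|_{L^2(-1,1)}.
\]
The right-hand side can be made arbitrarily small. We conclude by Lemma \ref{clt}(2), since $\|\Pi j\|^2=v^2\sigma$ and $\Gamma_N(T)\sim\sigma T/N$.
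\end{proof}

\section{The motion in space}

We now show that the bead $0$ stays close to the initial position of the chain, at the place indicated by $\xi$.

\begin{lemma}\label{geom}
Fix $\gep\in(0,1)$ and $p\ge1$. Let $n$ be large, $N\ge n$, $n^2\le T\le n^{3-\gep}$ and $L:=\sqrt{T/n}$. Outside an event of probability $C_pn^{-p}$, for every $t\le T$ there is an index $i(t)$ such that
\[
|X_0(t)-X_{i(t)}(0)|\le L^{2/5},\qquad |v\,i(t)-\xi(t)|\le L^{9/10}.
\]
\end{lemma}
\begin{proof}
Let $\vartheta:=\gep/10$, and lift the chain to $\T$ continuously in time. We claim that, outside an event of probability $C_pn^{-p}$,
\begin{itemize}
\item[(a)] $\varrho(y_i(t),y_l(t))\ge c_0|i-l|/2$ for $t\le T$ and $i,l\in[-n,n]$ with $|i-l|\ge n^\vartheta$;
\item[(b)] $|\xi(t)|\le Ln^\vartheta$ for $t\le T$;
\item[(c)] $|\ell_i(X(0))-vi|\le n^\vartheta\sqrt{|i|}$ for $|i|\le n/2$.
\end{itemize}
For (a) and (b) at integer times, use Lemmas \ref{speed} and \ref{average}. By \eqref{lz}, the oscillations of $\varrho(y_i,y_l)$ and of $\xi$ on a unit time interval have bounded moments of all orders. For (c), use \eqref{local} and Lemma \ref{gordin}. The claim follows from Markov's inequality with a high moment and a union bound over polynomially many events.

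We work on this event. Let $o:=y_0(0)$ and $r:=Ln^{2\vartheta}$; note that $r=o(n)$. Choose vertices $o_\pm$ on the geodesics from $o$ to $y_{\pm n}(0)$, at distance between $r$ and $r+1$ from $o$. Let $t'$ be the first time at which $\varrho(y_0(t),o)=r/2$, and let $t\le t'\wedge T$.

By (a), up to time $t$ the points $y_{\pm n}$ stay at distance more than $r+2$ from $o$. By continuity, $o_\pm$ still separates $y_{\pm n}(t)$ from $o$, and hence from $y_0(t)$. So $-\omega^0$ is the gradient of $\varrho(y_0,o_+)$ along the trajectory. The chain rule for Stratonovich integrals gives
\begin{equation}\label{xi}
\xi(t)=\varrho(o,o_+)-\varrho(y_0(t),o_+).
\end{equation}
By (a) and \eqref{loop}, the geodesics from $y_0(t)$ to $y_n(t)$ and to $y_{-n}(t)$ have a common part of length at most $Cn^\vartheta$. Thus $y_0(t)$ is within $Cn^\vartheta$ of the fixed geodesic $[o_-,o_+]$, and so is $o$. With \eqref{xi} and (b) this gives
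\[
\varrho(y_0(t),o)\le|\xi(t)|+Cn^\vartheta<r/2.
\]
Therefore $t'>T$.

The lift of the initial chain visits $o_-$ and $o_+$, so it covers $[o_-,o_+]$. Hence there is $i=i(t)\in[-n,n]$ with $\varrho(y_0(t),y_i(0))\le Cn^\vartheta$. Projecting to $\R^d$, we get $|X_0(t)-X_i(0)|\le Cn^\vartheta$. Moreover $\varrho(y_i(0),o)\le2Ln^\vartheta$, so that $|i|\le CLn^\vartheta$ by (a). The vertex $o_+$ separates $y_i(0)$ from $y_n(0)$, so \eqref{xi} gives $|\ell_i(X(0))-\xi(t)|\le Cn^\vartheta$. By (c),
\[
|vi-\xi(t)|\le CL^{1/2}n^{3\vartheta/2}.
\]
Since $n\le L^2$ and $\vartheta<1/10$, the lemma follows.
\end{proof}

\begin{prop}\label{moments}
For $\gep\in(0,1)$ and $p\ge2$ there is $C$ such that
\[
\|X_0(t)-X_0(0)\|_{L^p}\le C\big(t^{1/8}+(t/N)^{1/4}\big),\qquad 0\le t\le N^{3-\gep}.
\]
\end{prop}
\begin{proof}
Applying \eqref{lz} to constant forms, we get $\|X_0(t)-X_0(0)\|_{L^{2p}}\le C\sqrt t$. This settles the case of bounded $t$. For large $t$, apply Lemma \ref{geom} with $T=t$ and $n=\lfloor\sqrt t\rfloor\wedge N$. Then $L\le C(t^{1/4}+(t/N)^{1/2})$. By the bound just stated and the Cauchy--Schwarz inequality, the exceptional event gives a bounded contribution. Outside it,
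\[
|X_0(t)-X_0(0)|\le L^{2/5}+C\sqrt L\,\Big(1+\frac{|\xi(t)|}L\Big)\,\Xi,\qquad
\Xi:=\max_{|i|\le N}\frac{|X_i(0)-X_0(0)|}{\sqrt L\,(1+|i|/L)}.
\]
The variable $\Xi$ has bounded moments of all orders, by the maximal inequality of Lemma \ref{gordin} applied to the ranges $|i|\le2^lL$, $l\ge0$. So does $\xi(t)/L$, by Lemma \ref{average}. H\"older's inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $L_*:=\sqrt{\Gamma_N(T)}$ and choose $n$ as in Proposition \ref{tubelimit}. Then $L_*$ is comparable to $\sqrt{T/n}$, and $L_*=o(n)$. Set
\[
W_n(u):=L_*^{-1/2}\big(X_{\lfloor L_*u\rfloor}(0)-X_0(0)\big),\qquad Z^n_t:=\frac{\xi(Tt)}{vL_*}.
\]
On compact intervals, $W_n$ depends only on $o(n)$ central beads. By \eqref{donsker}, \eqref{mix} and Proposition \ref{tubelimit}, the pair $(W_n,Z^n)$ converges to the independent pair $(W,Z)$. The convergence is locally uniform in law for the first component, and in finite-dimensional distributions for the second.

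Fix $t_0>0$ and apply Lemma \ref{geom} with $\gep/2$ in place of $\gep$ and with time horizon $\max(n^2,t_0T)$. With probability tending to one, for $t\le t_0$,
\[
L_*^{-1/2}\big(X_0(Tt)-X_0(0)\big)=W_n\big(Z^n_t+o(1)\big)+o(1).
\]
Since $W$ is continuous, the finite-dimensional distributions converge to those of $W(Z)$.

By Proposition \ref{moments} and stationarity, an increment of the rescaled process over a time $s\le1$ has $L^p$ norm at most $C_ps^{1/8}$. Kolmogorov's criterion with $p>8$ gives tightness. The same bound gives uniform integrability of all powers, and hence convergence of the moments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $\Sigma$ is positive definite and that $0<\sigma,\kappa<\infty$. Every sequence of pairs $(T,N)$ has a subsequence along which $T/N^2$ converges in $[0,\infty]$. In each case $Z_1$ is a standard Gaussian variable. By Theorem \ref{main2},
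\[
\Gamma_N(T)^{-1/2}\,\E|X_0(T)-X_0(0)|^2\to\E|W(Z_1)|^2=\tr\Sigma\;\E|Z_1|=\tr\Sigma\,\sqrt{2/\pi}.
\]
The two special cases follow from \eqref{gamma}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arratia} R. Arratia, \emph{The motion of a tagged particle in the simple symmetric exclusion system on $\Z$}, Ann. Probab. 11 (1983).

\bibitem{bd} M. Barma, D. Dhar, \emph{Slow relaxation in a model with many conservation laws: deposition and evaporation of trimers on a line}, Phys. Rev. Lett. 73 (1994).

\bibitem{bes} A. Baumg\"artner, U. Ebert, L. Sch\"afer, \emph{Segment motion in the reptation model of polymer dynamics. II. Simulations}, J. Stat. Phys. 90 (1998).

\bibitem{bou} S. K. Bounebache, \emph{A random string with reflection in a convex domain}, arXiv preprint (2010).

\bibitem{chang} C.-C. Chang, \emph{Equilibrium fluctuations of nongradient reversible particle systems}, in Nonlinear Stochastic PDEs, IMA Vol. Math. Appl. 77, Springer, 1996.

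\bibitem{de} M. Doi, S. F. Edwards, \emph{The Theory of Polymer Dynamics}, Oxford University Press, 1986.

\bibitem{esb} U. Ebert, L. Sch\"afer, A. Baumg\"artner, \emph{Segment motion in the reptation model of polymer dynamics. I. Analytical investigation}, J. Stat. Phys. 90 (1998); arXiv:cond-mat/9710071.

\bibitem{ee} K. E. Evans, S. F. Edwards, \emph{Computer simulation of the dynamics of highly entangled polymers}, J. Chem. Soc. Faraday Trans. 2, 77 (1981).

\bibitem{fwk} J. Feldmeier, W. Witczak-Krempa, M. Knap, \emph{Emergent tracer dynamics in constrained quantum systems}, arXiv:2205.07901.

\bibitem{fot} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, de Gruyter, 1994.

\bibitem{dg} P.-G. de Gennes, \emph{Reptation of a polymer chain in the presence of fixed obstacles}, J. Chem. Phys. 55 (1971), 572--579.

\bibitem{gordin} M. I. Gordin, \emph{The central limit theorem for stationary processes}, Dokl. Akad. Nauk SSSR 188 (1969).

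\bibitem{harris} T. E. Harris, \emph{Diffusion with ``collisions'' between particles}, J. Appl. Probab. 2 (1965).

\bibitem{hp} E. Helfand, D. S. Pearson, \emph{Statistics of the entanglement of polymers: unentangled loops and primitive paths}, J. Chem. Phys. 79 (1983).

\bibitem{kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{kn} A. R. Khokhlov, S. K. Nechaev, \emph{Polymer chain in an array of obstacles}, Phys. Lett. A 112 (1985).

\bibitem{kv} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem{ks} K. Kuwae, T. Shioya, \emph{Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. 11 (2003).

\bibitem{vld} J. M. J. van Leeuwen, A. Drzewi\'nski, \emph{Stochastic lattice models for the dynamics of linear polymers}, Phys. Rep. 475 (2009); arXiv:1004.2370.

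\bibitem{lu} S. Lu, \emph{Equilibrium fluctuations of a one-dimensional nongradient Ginzburg--Landau model}, Ann. Probab. 22 (1994).

\bibitem{lz} T. J. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{nakao} S. Nakao, \emph{Stochastic calculus for continuous additive functionals of zero energy}, Z. Wahrsch. Verw. Gebiete 68 (1985).

\bibitem{ps} M. Peligrad, S. Sethuraman, \emph{On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion}, ALEA 4 (2008).

\bibitem{tian} X. Tian, Q. Liu, Z.-C. Yan, L. Gao, T. Shi, J. Chen, \emph{Testing the reptation picture: topological constraint from monomer dynamics}, arXiv:2608.13992.

\bibitem{var} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. 283, 1993.

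\bibitem{za} L. Zambotti, \emph{Integration by parts formulae on convex sets of paths and applications to SPDEs with reflection}, Probab. Theory Related Fields 123 (2002).

\end{thebibliography}

\end{document}
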